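# Bäcklund transformations and floating bodies without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary of a plane body that floats in every position is a Bäcklund transform of itself. We construct coordinates on the closed curves near the circle in which such transformations act by phase shifts, and use them to determine all floating bodies near the disc, at every density. For a dense $G_\delta$ set of densities we obtain infinite-dimensional families of strictly convex floating bodies with no symmetry. Thus Wegner's curves are not the only solutions of Ulam's plane problem at densities other than $1/2$, and the solutions need not be solitons.

## Introduction

Problem 19 of the Scottish Book [M], due to Ulam, asks which homogeneous solids float in equilibrium in every position. At density $1/2$ there are many. Auerbach [A] found plane solutions depending on an arbitrary function, and Ryabogin [R] constructed non-spherical solutions in higher dimensions.

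Much less is known at other densities, even in the plane. One line of work proves that the disc is the only solution when the wetted fraction of the perimeter has a special value. This has been done for $1/3$, $1/4$, $1/5$ and $2/5$ ([B-M-O], [T1], [A-K]), for $1/6$ [A-K-Z1], and, assuming central symmetry, for $1/8$ and $3/8$ [A-K-Z2].

A second line begins with Wegner ([W1], [W2]), who found one-parameter families of noncircular solutions in terms of elliptic functions. They all have dihedral symmetry, and they are solitons of the planar filament equation [B-L-P-T]. To our knowledge they are the only noncircular examples known away from density $1/2$. Wegner asked whether there are others [W2, §1]. Tabachnikov posed the problem of describing the convex curves of this kind [T1, Problem 2], and later conjectured that they are solitons [T2, Conjecture 5]. (Auerbach's case must of course be set aside.)

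Our starting point is an observation of Calini and Ivey [C-I1] about curves of constant torsion. A Bäcklund transform closes up when it comes from a Floquet solution of the associated linear system, and for an elastic rod it then merely shifts the phase of the curvature. We first extend this to every closed plane curve near the circle. Such a curve has a sequence of nonlinear Fourier coefficients, and the transformation rotates each of them through an angle that depends only on their moduli and on the Bäcklund parameter.

Next, we show that a body near the disc floats in every position exactly when these rotations reproduce a shift of arclength. This gives one resonance condition for each nonzero coefficient, and no condition on its phase (Theorem 2.1). The classification is local, but the neighbourhood is the same for all densities.

Last, we solve arbitrarily many resonance conditions simultaneously. For each $k$, an open dense set of densities admits $k$-parameter families of floating bodies with no symmetry. A dense $G_\delta$ set admits infinite-dimensional families, including smooth non-analytic ones (Theorem 2.4). This answers Wegner's question and disproves the soliton conjecture, even if the higher flows of the hierarchy are allowed.

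Several of our tools have well-known models. The quasimomentum is used as a coordinate in [M-O], and periodic problems are treated by Riemann–Hilbert methods in [M-N]. The uniqueness argument in §1.3 is the usual one for Baker–Akhiezer functions [Kr], and our coefficients are analogous to Birkhoff coordinates [K-P]. Double points are opened, with closure preserved, in the work on vortex filaments [C-I2], which builds on [G-S]. We prove everything we need from this circle of ideas.

Part I constructs the coordinates and computes the phase shifts. Part II contains the classification and the new floating bodies, and ends with some open questions.

## I. Closed Bäcklund transformations near the circle

### 1.1 Floating bodies and the Riccati equation

Let $K\subset\mathbb C$ be a convex body of perimeter $2\pi$, whose boundary $\gamma(s)$ is parametrized counterclockwise by arclength and has continuous curvature $\kappa>0$. A *waterline* for density $\delta\in(0,1)$ is a chord cutting off a cap of area $\delta|K|$. We say that $K$ *floats at density $\delta$* if, for every waterline, the segment joining the centroids of $K$ and of the cap is perpendicular to it.

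For $\ell>0$, the Bäcklund transformation is
$$\tilde\gamma=\gamma+2\ell e^{i\beta}\gamma',\qquad \beta'=\frac{\sin\beta}{\ell}-\kappa. \tag{1}$$
This is the torsion-zero case of [C-I1, Theorem 1.1], also known as the bicycle transformation. The differential equation says that the midpoint of the segment from $\gamma$ to $\tilde\gamma$ moves along that segment.

We use one classical fact ([A]; see also [W2, §1]): *if $K$ floats at density $\delta$, its waterlines have constant length $2\ell$, they cut off arcs of constant length $2h\in(0,2\pi)$, and their midpoints move along them.* In other words, $\gamma(s+2h)=\tilde\gamma(s)$ for a periodic solution $\beta\in(0,\pi)$ of (1).

In terms of $d=e^{-i\beta}/(2\ell)$ and $z=-1/\ell^2$, the transformation becomes
$$\tilde\gamma=\gamma+\gamma'/d,\qquad d'=d^2+i\kappa d+z/4. \tag{2}$$
For the circle, the linear equation associated to (2) has Floquet solutions $e^{-ips/2}$, where $z=p^2-1$. We will deform these by introducing singularities near the double points $p=\pm2,\pm3,\dots$. Throughout, primes denote $\partial/\partial s$ and dots denote $\partial/\partial p$.

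### 1.2 The multipliers

Let $\Lambda=\{n\in\mathbb Z:|n|\ge2\}$, and let $\Omega$ be the $p$-plane with the discs $|p-n|<1/4$, $n\in\Lambda$, removed. Let $B$ be the Banach algebra of Laurent series $\sum f_jt^j$ with norm $\sum|f_j|4^{-j}$. The projections $P_+$ and $P_-$ keep the terms with $j\ge0$ and $j<0$ respectively, and have ranges $B_\pm$.

For $u\in\ell^1(\Lambda,B_-)$, put $\mathcal Cu(p)=\sum u_n(p-n)$. For $p\in\Omega$ and $n\ne k$, we have $u_k(n-k+t)\in B_+$ and
$$|u_k(p-k)|\le\frac{\|u_k\|}{4|p-k|},\qquad \|u_k(n-k+t)\|\le\frac{\|u_k\|}{3|n-k|}, \tag{3}$$
as one checks on monomials.

For small $\tau\in\mathbb C$, let
$$y_\tau=t(1-\tau/t^2)^{1/2}=t-\tau/(2t)+O(\tau^2).$$
The map $(b,H)\mapsto b+P_+(y_\tau H)$ from $\mathbb C\times B_+$ to $B_+$ is an isomorphism at $\tau=0$, hence for small $\tau$. So each $g\in B_+$ determines a unique number $b_\tau g$ and a unique $Q_\tau g\in B_-$ with
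$$g+Q_\tau g=b_\tau g+y_\tau H,\qquad H\in B_+.$$
These linear maps are holomorphic in $\tau$ and real for real $\tau$. The operator $Q_\tau$ is $O(\tau)$, kills constants and preserves parity, while $b_\tau$ kills odd functions. If $g$ is *even*, then $H$ is odd, so $H/t\in B_+$ and
$$Q_\tau g=O(|\tau|^2\|g\|),\qquad b_\tau g=g(0)+\tfrac{\tau}{4}g_{tt}(0)+O(|\tau|^2\|g\|). \tag{4}$$

Let $X=[-1,1]\cup i\mathbb R$. The parameter $a$ will range over the $1/4$-neighbourhood of $X$.

**Lemma 1.1.** *Let $I=(I_n)_{n\ge2}$ be a complex sequence, small in $\ell^1$. There is a unique $v\in\ell^1(\Lambda,B_-)$ with $v_{-n}=-v_n$ such that $E_a(p)=(p-a)\exp\mathcal Cv(p)$ satisfies*
$$L_n:=\tfrac12\log\frac{E_a(n+t)}{E_a(-n+t)}\in b_n+y_{I_n}B_+\qquad(n\ge2) \tag{5}$$
*for some constants $b_n$. Put $\mu_{\pm n}(a)=e^{\pm2b_n}$. Then $v$ and $\mu_n$ are holomorphic in $(a,I)$, $v_n=0$ when $I_n=0$, and, uniformly in $a$ and $n$,*
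$$\|v\|=O\Big(\frac{\|I\|}{1+|a|}\Big),\qquad \mu_n(a)=-\frac{n-a}{n+a}\,e^{O(\|I\|)}. \tag{6}$$
*Moreover $E_{-a}(p)=-E_a(-p)$ and $\mu_n(-a)=1/\mu_n(a)$. Conjugating $a,p,I$ conjugates $E_a(p)$ and $\mu_n(a)$.*

*Proof.* Since $P_-L_n=v_n$, condition (5) reads $v_n=Q_{I_n}P_+L_n$, and then $b_n=b_{I_n}P_+L_n$. The right side of this equation for $v$ is affine in $v$, and by (3) its linear part has norm $O(\|I\|)$. Its constant part has norm $O(\|I\|/(1+|a|))$, because $Q$ kills constants and $\log(1+t/(\pm n-a))$ has norm $O(1/(1+|a|))$. The Neumann series gives existence, uniqueness, holomorphy and (6). The symmetries follow from uniqueness. $\square$

We define the spectral parameter by
$$z(p)=E_1(p)E_{-1}(p)=(p^2-1)e^{O(\|I\|)}.$$
It is even in $p$. For real $I$ it is real on $X$, and so maps $X\setminus\{\pm1\}$ onto $(-\infty,0)$.

### 1.3 The Floquet solution

Let $\xi\in\ell^1(\Lambda)$ be a small complex sequence. For $n\ge2$ set $I_n=\xi_n\xi_{-n}$, $\rho_n=-\mu_n(1)$, and
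$$Z_n=\begin{pmatrix}0&\rho_n^{1/2}\xi_n\\ \rho_n^{-1/2}\xi_{-n}&0\end{pmatrix},\qquad G_n=(1+Z_n/t)^{1/2},$$
using principal square roots. Note that $Z_n^2=I_n$. We say that a function $f$ on $\Omega$ *has type $\xi$* if
$$F_n:=\begin{pmatrix}f(n+t)\\ f(-n+t)\end{pmatrix}\in G_nB_+^2\qquad\text{for all }n\ge2.$$
We will need the commuting operations
$$(S_s\xi)_n=e^{ins}\xi_n,\qquad (T_a\xi)_n=\xi_n/\mu_n(a).$$
Both preserve $I$. By (6), $\|T_a\xi\|\le C\|\xi\|$ with $C$ independent of $a$, so all smallness assumptions below are uniform in $a$.

Let $\mathcal A$ be the algebra of $2\pi$-periodic functions of $s$ with norm $\sum|\hat f(n)|$.

**Lemma 1.2.** *There is a unique function $\chi(p;\xi)=1+\mathcal Cu(p)$ of type $\xi$. As elements of $\mathcal A$, both $\chi(p;S_s\xi)$ and its $s$-derivative depend holomorphically on $\xi$ and on $p\in\operatorname{int}\Omega$, and $\|\chi-1\|_{\mathcal A}=O(\|\xi\|)$. The part linear in $\xi$ is*
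$$\sum_{n\in\Lambda}\sqrt{\frac{n-1}{n+1}}\;\frac{\xi_ne^{ins}}{2(p-n)}. \tag{7}$$

*Proof.* For $f=1+\mathcal Cu$, the condition $P_-(G_n^{-1}F_n)=0$ is
$$(u_n,u_{-n})^T=P_-\big[(1-G_n^{-1})F_n\big].$$
Since $1-G_n^{-1}=Z_n/(2t)+\cdots$ has norm $O(|\xi_n|+|\xi_{-n}|)$, this is a contraction by (3). Its first iterate gives (7).

Now replace $\xi$ by $S_s\xi$, and measure the Laurent coefficients of $u_n$ in the algebra norm $\|f\|_n=\|f\|_{\mathcal A}+\|f'\|_{\mathcal A}/|n|$. The bound on $1-G_n^{-1}$ persists, because $\|e^{\pm ins}\|_n=2$. For $k\neq n$ we have $|k|\le2|n||n-k|$, so (3) gives $\|u_k(n-k+t)\|_n\le\|u_k\|_k$. The equation is therefore also a contraction in the norm $\sum\|u_n\|_n$, depending holomorphically on $\xi$, and its solution has norm $O(\|\xi\|)$. The remaining claims follow from (3), since $|k|/|p-k|\le1+4|p|$ on $\Omega$. $\square$

Define the nowhere vanishing function $\psi(s,p;\xi)=e^{-ips/2}\chi(p;S_s\xi)$, and put
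$$w_p=\psi'/\psi,\qquad \kappa=2iw_1,\qquad d_p=w_1-w_p.$$
Since $\log\chi$ is periodic in $s$, the mean value of $w_p$ is $-ip/2$.

**Proposition 1.3.** *For small $\xi$,*
$$(w_p-w_a)\,\psi(s,p;\xi)=-\tfrac i2E_a(p)\,\psi(s,p;T_a\xi), \tag{8}$$
$$w_{-a}(s;T_a\xi)=-w_a(s;\xi), \tag{9}$$
$$d_p'=d_p^2+i\kappa d_p+z(p)/4. \tag{10}$$

*Proof.* We may assume that $\xi$ has finite support, since (8), (9) and the integrated form of (10) pass to limits in $\ell^1$. Then only finitely many discs carry singularities. By Liouville's theorem and Lemma 1.2, a bounded holomorphic function of type $\xi$ is a constant multiple of $\chi(\cdot\,;\xi)$.

Let $\sigma=\operatorname{diag}(1,-1)$. Conjugation by $e^{-b\sigma}$ multiplies the upper and lower entries of $Z_n$ by $e^{-2b}$ and $e^{2b}$. Multiplication of $f$ by $e^{-ips/2}$ acts on $F_n$ as $e^{-its/2}e^{-ins\sigma/2}$. Hence $\psi$ has type $\xi$ for every $s$, and so does $\psi'$.

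We claim that division by $E_a$ turns type $\xi$ into type $T_a\xi$. By (5) and $v_{-n}=-v_n$, it acts on $F_n$ as
$$e^{-b_n\sigma}\,e^{-H_0}\,e^{-Hy\sigma},\qquad H_0,H\in B_+,\quad y=y_{I_n}.$$
Since $\sigma$ anticommutes with $Z_n$, and $y=t(1+Z_n/t)^{1/2}(1-Z_n/t)^{1/2}$, we have
$$y\sigma G_n=G_n(t-Z_n)\sigma.$$
So the last two factors preserve $G_nB_+^2$, and the first one changes the type as claimed.

It follows that $e^{ips/2}(\psi'-w_a\psi)/E_a$ has type $S_sT_a\xi$. It is regular at $p=a$ by the definition of $w_a$, and it tends to $-i/2$ at infinity. This proves (8).

Write $\tilde w=w_{-a}(s;T_a\xi)$. Since $T_{-a}T_a$ is the identity, two applications of (8) give
$$(\partial_s-\tilde w)(\partial_s-w_a)\psi=-\tfrac14E_aE_{-a}\psi.$$
As $p\to\infty$ we have $\psi''/\psi=-p^2/4+O(1)$ and $\psi'/\psi=-ip/2+O(1/p)$, while the even function $E_aE_{-a}$ is $p^2+O(1)$. The terms of order $p$ give (9). For $a=1$ the identity now reads $w_p'+w_p^2=w_1'+w_1^2-z(p)/4$, which is (10). $\square$

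### 1.4 Nonlinear Fourier coefficients

By (8), $w_p-w_a$ never vanishes when $p\ne a$. So
$$\Gamma(s;\xi)=\frac{\psi(s,-1;\xi)}{\psi(s,1;\xi)}$$
is a $2\pi$-periodic immersed curve, with $\Gamma'/\Gamma=-d_{-1}$. Since $z(-1)=0$, (10) gives $\Gamma''/\Gamma'=i\kappa$. We call $\xi$ *real* if $\xi_{-n}=\bar\xi_n$, in which case $I_n=|\xi_n|^2$.

**Theorem 1.4.**

*(a) For small real $\xi$, the curve $\Gamma$ has constant speed, and $\gamma=\Gamma/|\Gamma'|$ is a convex curve with curvature $\kappa(s;\xi)>0$. Every closed curve of length $2\pi$ with $\|\kappa-1\|_{\mathcal A}$ sufficiently small arises, up to a rigid motion, from a unique small real $\xi$.*

*(b) The curvatures $\kappa(s+s_0)$ and $\kappa(-s)$ correspond to $S_{s_0}\xi$ and to $\check\xi=(\xi_{-n})$.*

*(c) The curvature is $C^\infty$ if and only if $\xi_n$ decays faster than every power of $n$, and is analytic if and only if $\xi_n$ decays exponentially. If $\sum|n|^r|\xi_n|$ is finite then $\kappa\in C^r$, and $\kappa\to1$ in $C^r$ as this sum tends to zero.*

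*Proof.* By (7),
$$\kappa=1+\sum_{n\in\Lambda}\frac{|n|}{\sqrt{n^2-1}}\,\xi_ne^{ins}+O(\|\xi\|^2)\quad\text{in }\mathcal A.$$
So $\Phi(\xi)=(\hat\kappa(n))_{n\in\Lambda}$ is biholomorphic between neighbourhoods of zero in $\ell^1(\Lambda)$. By construction, $\kappa(s;S_{s_0}\xi)=\kappa(s+s_0;\xi)$.

Replacing $f(p)$ by $f(-p)$ exchanges the two off-diagonal entries of $Z_n$ and changes their signs. By the choice of $\rho_n$, this turns type $\xi$ into type $T_1\check\xi$. Hence $\psi(-s,-p;\xi)=\psi(s,p;T_1\check\xi)$. Setting $p=-1$ and using (9), we get $\kappa(s;\check\xi)=\kappa(-s;\xi)$, which completes (b).

Similarly $\overline{\psi(-s,\bar p;\xi)}=\psi(s,p;\bar\xi)$, so $\kappa(s;\bar\xi)=\overline{\kappa(-s;\xi)}$. Thus the sequence $(\bar\xi_{-n})$ produces $\bar\kappa$. For real $\xi$ the function $\kappa$ is therefore real, close to $1$ and of mean $1$. This proves the first part of (a).

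Conversely, let $\kappa_1$ be the curvature of a closed curve, with $\|\kappa_1-1\|_{\mathcal A}<\eta$. Define $\xi$ by $\Phi(\xi)=(\hat\kappa_1(n))_{n\in\Lambda}$. It is real, by the injectivity of $\Phi$. Then $\kappa_1$ and $\kappa_2=\kappa(\cdot\,;\xi)$ differ only in their first harmonics. Choose tangent angles $\varphi_j=s+O(\eta)$ with $\varphi_1-\varphi_2=\alpha e^{is}+\bar\alpha e^{-is}$. Both curves are closed, so
$$0=\int_0^{2\pi}(e^{i\varphi_1}-e^{i\varphi_2})\,ds=2\pi i\bar\alpha+O(\eta|\alpha|).$$
Hence $\alpha=0$ when $\eta$ is small.

For (c), the orbit $s\mapsto S_s\xi$ is $C^r$ in $\ell^1$ exactly when $\sum|n|^r|\xi_n|<\infty$, and is analytic exactly when $\xi_n$ decays exponentially. The maps $\Phi^{\pm1}$ are holomorphic and commute with $S_s$, so they preserve these properties. The last assertion follows from the chain rule. $\square$

### 1.5 The phase shifts

Take $a=-ic$ with $|\operatorname{Im}c|<1/4$, and let $v$ be as in Lemma 1.1. For $p\in\Omega$ with $\operatorname{Re}p>1/2$, define
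$$\Theta(p)=\frac\pi2+\frac i2\Big[\log(p+ic)-\log(p-ic)+\mathcal Cv(p)-\mathcal Cv(-p)\Big],$$
using principal logarithms. Then $E_a(p)/E_a(-p)=e^{-2i\Theta(p)}$.

With a suitable branch in (5), $\Theta(n+t)$ and $iL_n$ have the same even part. Write this even part as $g_n+\nu_n$, with $g_n\in B_+$ and $\nu_n\in B_-$. Taking even parts in Lemma 1.1 gives a closed linear system for the $\nu_n$, again a contraction:
$$\Theta(p)=\frac\pi2-\arctan\frac cp+\sum_{n\ge2}\big[\nu_n(p-n)-\nu_n(p+n)\big],\qquad \nu_n=Q_{I_n}g_n. \tag{11}$$
We define the *phase shifts* by
$$\Theta_n=b_{I_n}g_n,\qquad\text{so that}\qquad \mu_n(-ic)=e^{-2i\Theta_n}. \tag{12}$$

All these quantities are holomorphic functions of $(c,I)$ alone. By (11) they are real when $c$, $I$ and $p$ are real. In that case
$$0<\Theta(1)<\pi, \tag{13}$$
because $\pi/2-\arctan c$ is at distance at least $(1+c^2)^{-1/2}$ from $0$ and $\pi$, and the correction is smaller than this by (6).

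The next result extends to all curves near the circle the phase shift found for elastic rods in [C-I1, §1.5].

**Theorem 1.5.** *Let $\gamma=\Gamma/|\Gamma'|$ have small real coefficients $\xi$. Let $\tilde\gamma$ be given by (1), for any $\ell>0$ and any $2\pi$-periodic real solution $\beta$. Then, for some $c\in\mathbb R$,*
$$\tilde\gamma(s)=e^{2i\Theta(1)}\,\frac{\Gamma(s;\tilde\xi)}{|\Gamma'(s;\xi)|},\qquad \tilde\xi_{\pm n}=e^{\pm2i\Theta_n}\xi_{\pm n}. \tag{14}$$

*Proof.* Choose $a\in X\setminus\{\pm1\}$ with $z(a)=-1/\ell^2$. Then $d=e^{-i\beta}/(2\ell)$, $d_a$ and $d_{-a}$ are periodic solutions of the same Riccati equation (2). Its monodromy is a Möbius map, whose multiplier at $d_a$ is
$$\exp\int_0^{2\pi}(2d_a+i\kappa)\,ds=e^{2\pi ia}.$$

If $a\ne0$, this is not $1$, so there are at most two periodic solutions. Since $d_a$ and $d_{-a}$ have different means, $d$ is one of them.

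If $a=0$ and $d\ne d_0$, then $d-d_0$ never vanishes, and the periodic function $\psi(s,0)^{-2}/(d-d_0)$ has derivative $-\psi(s,0)^{-2}$. This is impossible, because $\psi(s,0)$ is close to $1$.

So we may assume that $d=d_a$, which has mean $i(a-1)/2$. By (1), the mean of $\sin\beta/\ell$ is $1$, so the mean of $\operatorname{Im}d$ is $-1/2$. Hence $a=-ic$ with $c$ real. Dividing (8) at $p=-1$ by (8) at $p=1$ gives
$$\Gamma(s;T_a\xi)=\frac{E_a(1)}{E_a(-1)}\Big(\Gamma+\frac{\Gamma'}{d_a}\Big),$$
and this is (14). $\square$

## II. Floating bodies

### 2.1 The floating condition

Let $K(\xi)$ be the body bounded by the curve $\gamma$ of Theorem 1.4. Up to similarity, these bodies include all those whose boundary is sufficiently $C^3$-close to a circle.

**Theorem 2.1.** *There is $\eta>0$ with the following property. If $\xi$ is real, $\|\xi\|<\eta$ and $0<\delta<1$, then $K(\xi)$ floats at density $\delta$ if and only if there is $c\in\mathbb R$ such that*
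$$\Theta(1)-\dot\Theta(1)=\pi\delta,\qquad n\Theta(1)-\Theta_n\in\pi\mathbb Z\quad\text{for all }n\ge2\text{ with }I_n\ne0. \tag{15}$$
*In that case the area is $2\pi/\dot z(1)$, the wetted arcs have length $2\Theta(1)$, and the waterlines have length $2|z(-ic)|^{-1/2}$. In particular, neither the conditions nor these quantities involve the phases of the $\xi_n$.*

*Proof.* Suppose first that the resonance conditions in (15) hold. Put $a=-ic$, $h=\Theta(1)$, $d=d_a$ and $z(a)=-1/\ell^2$. The conditions say that $T_a\xi=S_{2h}\xi$, so (8) becomes
$$\psi(s+2h,p)=\frac{2ie^{-iph}}{E_a(p)}\,(w_p-w_a)\,\psi(s,p). \tag{16}$$
Write $\tilde\gamma(s)=\gamma(s+2h)$, $V=\tilde\gamma-\gamma$ and $x=w_{-1}-w_a$. Taking the quotient of (16) at $p=-1$ and $p=1$, and then using (10), we find
$$\tilde\gamma=\frac{x\gamma}{d},\qquad V=\frac{\gamma'}{d},\qquad \tilde\gamma'=\frac{\gamma'}{4\ell^2d^2}. \tag{17}$$
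Both curves have unit speed, so $|V|=2\ell$.

Let $K_s$ be the cap bounded by the arc from $\gamma(s)$ to $\tilde\gamma(s)$ and its chord. We must compute its area and centroid. Set $q=\dot z(1)/4=-\dot z(-1)/4$, a real number close to $1/2$. Differentiating (10) in $p$ gives
$$\dot w_p'=(2d_p+i\kappa)\dot w_p-\dot z(p)/4.$$
Since $d_1=0$ and $d_{-1}=-\gamma'/\gamma$, it follows that
$$\Big(\frac{\dot w_1}{\gamma'}\Big)'=-q\bar\gamma',\qquad \Big(\frac{\gamma^2\dot w_{-1}}{\gamma'}\Big)'=q\gamma^2\bar\gamma'. \tag{18}$$

*The area.* The first equation gives $\dot w_1=-q(\bar\gamma-b)\gamma'$ for a constant $b$. The mean of $\dot w_1$ is $-i/2$, and $\oint\bar\gamma\,d\gamma=2i|K|$, so $2q|K|=\pi$. The logarithmic $p$-derivative of (16) at $p=1$ is
$$\int_s^{s+2h}\dot w_1=-ih-\frac{\dot E_a(1)}{E_a(1)}+\frac{\dot w_1(s)}{d(s)}.$$
By (17), this says that
$$q\int_s^{s+2h}\big(\bar\gamma-\bar\gamma(s)\big)\,d\gamma=ih+\frac{\dot E_a(1)}{E_a(1)}.$$
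For real $p$, Lemma 1.1 gives $\overline{E_a(p)}=-E_a(-p)$, so $\arg E_a\equiv\pi/2-\Theta$ modulo $\pi$. Taking imaginary parts, we obtain $2q|K_s|=h-\dot\Theta(1)$. Hence
$$\pi|K_s|/|K|=\Theta(1)-\dot\Theta(1)\qquad\text{for all }s. \tag{19}$$

*The centroids.* For any region $D$, Stokes' theorem gives $\oint_{\partial D}\zeta^2\,d\bar\zeta=-4i\int_D\zeta\,dA$. Integrating the second equation in (18) over a period therefore shows that the centroid of $K$ is the origin.

Next, the logarithmic $s$-derivative of (16), together with (10), gives
$$w_p(s+2h)=-w_a+\frac{z(a)-z(p)}{4(w_p-w_a)},\qquad\text{so}\qquad \dot w_{-1}(s+2h)=\frac qx+\frac{\dot w_{-1}}{4\ell^2x^2}.$$
Multiply the last equation by $\tilde\gamma^2/\tilde\gamma'=4\ell^2x^2\gamma^2/\gamma'$. By (18) and (17),
$$\int_s^{s+2h}\gamma^2\,d\bar\gamma=\frac{4\ell^2x\gamma^2}{\gamma'}=\gamma\tilde\gamma\bar V.$$
The same integral along the chord is $(\gamma^2+\gamma\tilde\gamma+\tilde\gamma^2)\bar V/3$. The difference is $-V^2\bar V/3$, and so
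$$\int_{K_s}\zeta\,dA=-\frac{i\ell^2}{3}\,V.$$
This vector is perpendicular to the chord. As $s$ runs over a period the chord takes every direction, so $K$ floats at the density given by (19).

Conversely, suppose that $K(\xi)$ floats at density $\delta$. By §1.1, for some $h\in(0,\pi)$ the curve
$$\gamma(s+2h)=e^{2ih}\,\Gamma(s;S_{2h}\xi)/|\Gamma'(s;\xi)|$$
has the form (14). Comparing curvatures gives $\tilde\xi=S_{2h}\xi$, by Theorem 1.4. Then $e^{2ih}=e^{2i\Theta(1)}$, and $h=\Theta(1)$ by (13). Thus the resonance conditions hold, and (19) identifies the density. $\square$

*Examples.* For $I=0$ we have $c=\cot h$ and $\pi\delta=h-\sin h\cos h$. The $n$th resonance then occurs when $n\sin h\cos nh=\cos h\sin nh$, the known condition for an infinitesimal deformation of the circle ([W1], [T1]). For $c=0$, (11) gives $\Theta\equiv\Theta_n=\pi/2$ for all $I$. So every $K(\xi)$ whose even coefficients vanish floats at density $1/2$, which accounts for Auerbach's arbitrary function.

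### 2.2 Opening a double point

We now solve (15), adding one mode at a time. We continue to write $h=\Theta(1)$.

Let $N$ be a finite set of integers $\ge2$, and let $I_j=0$ for $j\notin N$. A *branch with modes $N$* over an open interval $U\subset(0,1)$ is a real-analytic map $\delta\mapsto\mathbf x(\delta)=(c,(I_j)_{j\in N})$, with $c\ne0$ and with small $I_j>0$, that solves
$$h-\dot\Theta(1)=\pi\delta,\qquad jh-\Theta_j=\pi k_j\quad(j\in N) \tag{20}$$
for fixed integers $k_j$. We also require that the Jacobian of (20) with respect to $\mathbf x$ be invertible, and that $dh/d\delta\ne0$ along the branch. The disc gives branches with $N=\emptyset$ over $(0,1/2)$ and $(1/2,1)$.

Fix any sequence $\varepsilon_n>0$ with $n^2\varepsilon_n\to0$.

**Lemma 2.2.** *Let $\mathbf x(\delta)$ be a branch with modes $N$ over $U$, and let $J\subset U$ be a compact interval with nonempty interior. For every sufficiently large $n$, there is a branch with modes $N\cup\{n\}$ over a subinterval of $J$, on which $\varepsilon_n^2/2<I_n<2\varepsilon_n^2$ and the remaining variables equal $\mathbf x(\delta)+O(\varepsilon_n^4)$.*

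*Proof.* Let $n\notin N$ and introduce the variable $\tau=I_n$. The functions $h$, $\dot\Theta(1)$, $\Theta_j$ $(j\in N)$ and $\Theta_n$ are holomorphic in $(\mathbf x,\tau)$ on a fixed complex neighbourhood of $\mathbf x(J)\times\{0\}$, and bounded there uniformly in $n$. All estimates below are uniform in $n$.

The variable $\tau$ enters (11) only through $Q_\tau$ acting on an even function. By (4), it changes the solution of (11) by $O(\tau^2)$. So the equations (20) differ by $O(\tau^2)$ from those of the given branch, which do not involve $n$. The implicit function theorem solves them in the form
$$\mathbf x=\mathbf x(\delta)+O(\tau^2),$$
holomorphically on a neighbourhood of $J\times\{0\}$ independent of $n$.

It remains to arrange that $f:=h-\Theta_n/n$ lies in $(\pi/n)\mathbb Z$. By (4) and (12),
$$f(\delta,\tau)=h(\delta)-\frac{\Theta(n;\delta)}{n}-\frac{\tau\,\ddot\Theta(n;\delta)}{4n}+O(\tau^2).$$
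Here $h(\delta)$ and $\Theta(p;\delta)$ belong to the given branch, for which $\Theta$ is holomorphic across the $n$th disc. The remainder is holomorphic, so it may be differentiated using Cauchy's estimates.

For the given branch the sum in (11) is finite. It is $O(p^{-3})$ at infinity, since each $\nu_j$ is even. Hence $\ddot\Theta(n;\delta)=-2c/n^3+O(n^{-5})$. At $\tau=\varepsilon_n^2=o(n^{-4})$ we obtain, uniformly on $J$,
$$f=h(\delta)+o(1),\qquad \frac{\partial f}{\partial\delta}=\frac{dh}{d\delta}+o(1),\qquad \frac{\partial f}{\partial\tau}=\frac{c+o(1)}{2n^4}.$$

Since $h(J)$ has interior, for large $n$ there is an interior point $\delta_*$ of $J$ with $f(\delta_*,\varepsilon_n^2)\in(\pi/n)\mathbb Z$. Since $c\neq0$ on $J$, we have $\partial f/\partial\tau\ne0$ there. Up to the factor $n$, this derivative is the Schur complement of the old Jacobian in the new one, which is therefore invertible. So the enlarged system has an analytic solution near $\delta_*$, with $d\tau/d\delta=O(n^4)$ at $\delta_*$.

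Finally, $h=h(\delta)+O(\tau^2)$. Its derivative along the new solution at $\delta_*$ thus differs from the old one by $O(\tau^2)+O(\tau n^4)=o(1)$, and is nonzero. We restrict to a small interval about $\delta_*$. $\square$

**Proposition 2.3.** *Let $n_0$ be sufficiently large. There are open dense subsets $D_1\supset D_2\supset\cdots$ of $(0,1)\setminus\{1/2\}$, with intersection $D_\infty$, having the following property. For $1\le g\le\infty$ and each $\delta\in D_g$, the equations (15) have a real solution $(c,I)$ such that $N=\{n:I_n\ne0\}$ consists of exactly $g$ primes $\ge n_0$, and*
$$\varepsilon_n^2/2\le I_n\le2\varepsilon_n^2\qquad(n\in N). \tag{21}$$

*Proof.* Choose $n_0$ so that $\sum_{n\ge n_0}\varepsilon_n$ is small. Then data satisfying (21) lie in the range of all the preceding results.

Begin with the two branches of the disc. Suppose we have disjoint open intervals with dense union $D_g$, each carrying a branch with $g$ modes on which (21) holds strictly. By Lemma 2.2, every subinterval of one of them contains an interval carrying a branch with one more prime mode $n\ge n_0$. Taking $n$ large, we ensure that (21) remains strict and that each old variable moves by less than $2^{-g}$. A maximal disjoint family of such intervals has dense union, which we call $D_{g+1}$.

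For $\delta\in D_\infty$, this produces a sequence of solutions in which $c$ and each $I_n$ converge. By (21) and dominated convergence, $I$ converges in $\ell^1$. The equations (15) and the bounds (21) pass to the limit. $\square$

### 2.3 Asymmetric floating bodies

**Theorem 2.4.**

*(a) For each integer $k\ge1$, there is an open dense set of densities $\delta\in(0,1)$ each of which admits a continuous family of convex bodies floating at density $\delta$, parametrized by $[0,1]^k$. Their boundaries are analytic and positively curved. No two of them are similar, and none is invariant under a nontrivial isometry. They have the same perimeter, area, waterline length and wetted length.*

*(b) For every $\delta$ in a dense $G_\delta$ subset of $(0,1)$, there are such families parametrized by the Hilbert cube $[0,1]^{\mathbb N}$. For these $\delta$ and any $r\ge2$, the boundaries may instead be taken $C^\infty$ but not analytic, or $C^r$ but not $C^\infty$. In all three cases they may be taken arbitrarily $C^r$-close to the circle.*

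*Proof.* Take $(c,I)$ from Proposition 2.3, with $g=k+1$ or $g=\infty$, and let $m=\min N$. For $n\in N$ set
$$\xi_{\pm n}=\sqrt{I_n}\,e^{\pm i\alpha_n},\qquad \alpha_m=0,\qquad \frac{\pi}{3m}\le\alpha_n\le\frac{2\pi}{3m}\quad(n\ne m),$$
and let all other coefficients vanish. The bodies $K(\xi)$ depend continuously on $\alpha$. By Theorem 2.1 they all float at density $\delta$, and share the four quantities listed.

A similarity between the bodies with phases $\alpha$ and $\tilde\alpha$ is an isometry, since the perimeters agree. By Theorem 1.4(b), there are a sign and a number $s_0$ such that
$$\tilde\alpha_n\equiv\pm(\alpha_n+ns_0)\pmod{2\pi}\qquad(n\in N).$$
Taking $n=m$ gives $ms_0\in2\pi\mathbb Z$, so $\tilde\alpha_n\equiv\pm\alpha_n$ modulo $2\pi/m$. In the chosen range this forces the plus sign and $\tilde\alpha=\alpha$. Then $ns_0\in2\pi\mathbb Z$ for two distinct primes $n$. Hence $s_0\in2\pi\mathbb Z$, and the isometry is the identity.

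By (21) and Theorem 1.4(c), the choices
$$\varepsilon_n=e^{-n},\qquad \varepsilon_n=e^{-\sqrt n},\qquad \varepsilon_n=n^{-r-3}$$
give the three kinds of regularity, and the curves approach the circle in $C^r$ as $n_0\to\infty$. For (b), intersect the sets $D_\infty$ over these countably many choices of $(\varepsilon_n)$ and $n_0$, and apply Baire's theorem. $\square$

Since Wegner's bodies have dihedral symmetry, none of these is among them. We now turn to the soliton conjecture. The planar filament equation $\gamma_t=(\kappa^2/2+i\kappa')\gamma'$ induces the mKdV equation $\kappa_t=\kappa'''+\frac32\kappa^2\kappa'$. A *soliton* is a curve that moves under it by rigid motions and shifts of arclength.

**Corollary 2.5.** *For an open dense set of densities, there are analytic convex floating bodies whose boundaries are not solitons. For a dense $G_\delta$ set, there are smooth ones whose curvature is not stationary for any nontrivial finite linear combination of the flows of the mKdV hierarchy.*

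*Proof.* The curvature of a soliton satisfies $\kappa''+\kappa^3/2=\lambda_1\kappa+\lambda_0$ for constants $\lambda_0,\lambda_1$. It is therefore even about each of its critical points, and the curve has an axis of symmetry. The bodies of Theorem 2.4(a) have none.

A stationary equation of the hierarchy expresses some derivative of $\kappa$ as a polynomial in the lower ones, so its solutions are analytic. This excludes the smooth non-analytic bodies of Theorem 2.4(b). $\square$

*Remark.* Since $dh/d\delta\ne0$, every branch passes through rational values of the wetted fraction $h/\pi$. So there are rational fractions other than $1/2$ admitting families of floating bodies of arbitrarily large dimension, in contrast with the rigid fractions listed in the introduction.

### 2.4 Further research

*Bodies far from the disc:* Theorem 2.1 assumes that the curvature is nearly constant. A classification of all convex floating bodies would seem to require a continuation of the coefficients $\xi_n$ to all convex curves. The linear system is not self-adjoint, and we do not know whether such a continuation exists.

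*Prescribed wetted fractions:* Theorem 2.4 is a statement about Baire category, and it does not decide whether a given density or wetted fraction admits noncircular solutions. Near the disc, (15) reduces this to a question of Diophantine approximation. The fractions $1/n$ are a natural test case.

*Curves in space:* The transformation of [C-I1] acts on curves of any constant torsion. It would be interesting to construct similar coordinates near a closed elastic rod, and to find the knots that are their own Bäcklund transforms.
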